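\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{remark}[theo]{Remark}
\newtheorem{assumptions}[theo]{Hypotheses}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cP{\mathcal P}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cS{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Stripe formation in membranes beyond the onset of instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Seul--Andelman model of a two-component membrane, line tension favors large domains, while a coupling between composition and curvature favors small ones. Fonseca, Hayrapetyan, Leoni, and Zwicknagl proved that microdomains do not form under strong surface tension, and asked what happens when the tension is lowered.

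We answer this question in the physical dimension two for a class of symmetric double-well potentials. There is a single critical tension, and it equals that of the one-dimensional problem. Above it the ground states are uniform. Below it they are straight periodic stripes with a unique profile, and in a large sample of arbitrary shape every almost minimizer is close to such stripes near most points. For the standard double well with quadratic growth the result holds at every value of the tension. The proof is a calibration built on a field of one-dimensional extremals.
\end{abstract}

\section{Introduction}

Mixed lipid bilayers can separate into domains of a definite size, often called rafts, instead of two macroscopic phases. Striped and hexagonal arrays of domains were observed in \cite{RKG}. Komura, Shimokawa, and Andelman \cite{KSA} related these patterns to the tension of the membrane, using the energy (see \cite{LA,SA})
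\[
\int \Big( f(\phi)+\frac{b_0}2|\nabla\phi|^2+\frac{\sigma_0}2|\nabla h|^2+\frac{\kappa_0}2(\Delta h)^2+\Lambda\phi\,\Delta h\Big)dx .
\]
Here $\phi$ is the composition, $h$ is the height of the membrane, $\sigma_0$ is its surface tension, and $\kappa_0$ is its bending rigidity. Fonseca, Hayrapetyan, Leoni, and Zwicknagl \cite{FHLZ} eliminated $h$ and arrived at the functional
\begin{equation}\label{F}
\cF_\eps[u]:=\frac1\eps\int_\Omega\Big(W(u)-u^2+(1-q)\eps^2|\nabla u|^2+u(1-\eps^2\Delta)^{-1}u\Big)dx ,
\end{equation}
with Neumann conditions in the resolvent. The potential is $W=2\kappa_0f/\Lambda^2$, the number $\eps$ is inversely proportional to the size of the sample, and $q=1-b_0\sigma_0/\Lambda^2$ increases as the tension is lowered. For $q\le0$ the functional is nonnegative. It is proved in \cite{FHLZ} that for small $q>0$ it $\Gamma$-converges to a multiple of the perimeter. The bifurcation at larger $q$, and the formation of microdomains, were left open.

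Further sharp interface limits were obtained in \cite{BKM,GHPZ}. In one dimension, Ren and Wei \cite{RW} studied layered solutions, and Ginster, Pe\v si\'c, and Zwicknagl \cite{GPZ} found the scaling of the minimal energy under the constraint $|u|\le1$. Periodicity of one-dimensional minimizers of related energies was proved by M\"uller \cite{Mu} and by Giuliani, Lebowitz, and Lieb \cite{GLL}.

In the plane one must also exclude curved layers, droplets, and labyrinths. For a diffuse interface model with an anisotropic energy this was done near criticality by Daneri, Kerschbaum, and Runa \cite{DKR}. For isotropic \emph{sharp} interface energies, stripes were shown to be optimal by Daneri and Runa \cite{DR} for power law kernels near criticality, and by Reggiani \cite{R1,R2} for Coulomb and Yukawa kernels. The Yukawa case is the sharp interface analogue of \eqref{F}, and \cite{R1,R2} are the closest results to ours. They do not apply to \eqref{F}, where for fixed $q$ the interfaces and the domains both have width of order $\eps$ and the optimal profile is not explicit.

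We prove that stripes are the exact ground states of \eqref{F} in the plane as soon as $q$ exceeds the one-dimensional threshold (Theorem \ref{T1}), and we describe almost minimizers in general domains (Theorem \ref{T2}). The main example is
\begin{equation}\label{W0}
W_0(s):=\tfrac14(1-s^2)^2\quad\text{for }|s|\le1,\qquad W_0(s):=(|s|-1)^2\quad\text{for }|s|\ge1 .
\end{equation}
It satisfies the hypotheses of \cite{FHLZ}, and for it every $q\in(0,1)$ is covered. The same is true for wells of arbitrary depth under the constraint $|u|\le1$. The pure quartic potential is treated in an explicit range of parameters.

We add to the energy density the divergence of a vector field that depends on two functions $\varphi$ and $g$ of the composition $u$ and of the modulus $p$ of the induced field. A calibration directed along the induced field, corrected by a second divergence term, was used for sharp interfaces in \cite{R2}. Divergences and Jacobians are combined in \cite{DMSS} to calibrate magnetic skyrmions. In our case there are no formulas for $\varphi$ and $g$. We take for $\varphi$ the action of a field of extremals, as in the classical theory of Weierstrass, and we obtain $g$ by integration along the extremals. The central point is the inequality $|\nabla g|^2\le p\,\partial_pg$ of Proposition \ref{key}, which expresses that bending the layers costs energy.

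Our results do not give the whole phase diagram. We consider only even potentials in dimension two, and we do not treat the hexagonal phases expected at asymmetric composition. The proof uses that $u$ is monotone along the extremals. This is why steep wells are allowed only under the constraint $|u|\le1$.

\section{Preliminaries, Notation, and Statement of Results}

If $D$ is a flat torus or a bounded open set of class $C^2$, and $u\in H^1(D)$, we set
\[
\cG_q[u;D]:=\int_D\Big(W(u)-u^2+(1-q)|\nabla u|^2+u(1-\Delta)^{-1}u\Big)dx .
\]
For $\Omega\subset\R^2$ we then have $\cF_\eps[u]=\eps\,\cG_q[u(\eps\,\cdot);\Omega/\eps]$. The least energy density of one-dimensional patterns and the corresponding threshold are
\[
e(q):=\inf\Big\{\tfrac1L\,\cG_q[u;\R/L\mathbb Z]:\ L>0,\ u\in H^1(\R/L\mathbb Z)\Big\},\qquad q_c:=\sup\{q:\ e(q)=0\}.
\]

\begin{assumptions}\label{hyp}
The potential $W$ is even, $W\in C^2([-1,1])$, $W(1)=0<W(0)$, and
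\begin{equation}\label{star}
W'(s)\le0\le(1-s)W'(s)+2W(s)\qquad\text{for }0\le s\le1 .
\end{equation}
Moreover, one of the following holds. In each case we specify an interval $I_W\subset(0,1)$ of values of $q$.
\begin{enumerate}
\item[(A)] $W\in C^2(\R)$ and $W(s)=w_0^2(|s|-1)^2$ for $|s|\ge1$, where $0<w_0\le1$. The interval $I_W$ is given by $1-\sqrt{1-q}<w_0$.
\item[(B)] $W(s)=\mu(1-s^2)^2$ on $\R$, where $0<\mu\le\frac1{20}$. The interval $I_W$ is given by $(1-\sqrt{1-q})^2\le\frac3{20}-2\mu$.
\item[(C)] $W=+\infty$ outside $[-1,1]$, and $I_W:=(0,1)$.
\end{enumerate}
\end{assumptions}

The second inequality in \eqref{star} says that $W(s)/(1-s)^2$ is nondecreasing on $[0,1)$. All positive multiples of $(1-s^2)^2$ and of $1-s^2$ satisfy \eqref{star}. The potential \eqref{W0} is of type (A), with $w_0=1$ and $I_W=(0,1)$.

\begin{theo}\label{T1}
Assume Hypotheses \ref{hyp}. Then $0<q_c<\sup I_W$. For every $q\in I_W$, every flat two-dimensional torus $D$, and every $u\in H^1(D)$,
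\begin{equation}\label{main}
\cG_q[u;D]\ge e(q)\,|D| .
\end{equation}
Moreover:
\begin{enumerate}
\item If $q<q_c$, then $\cG_q[u;D]\ge\frac{q_c-q}{1+q_c}\int_D\big(W(u)+|\nabla u|^2\big)dx$. In particular, the only minimizers are $\pm1$.
\item If $q>q_c$, then $-\infty<e(q)<0$. There are $L>0$ and a nonconstant odd function $U\in C^1(\R)$, depending only on $W$ and $q$, such that equality holds in \eqref{main} if and only if the periodic lift of $u$ belongs to
\[
\cS:=\{x\mapsto U(x\cdot n-\tau):\ n\in\mathbb S^1,\ \tau\in\R\}.
\]
The function $U$ is nondecreasing on $[-L,L]$ and satisfies $U(2L-x)=U(x)$, so it has period $4L$.
\end{enumerate}
\end{theo}

Thus, on every torus that accommodates the period $4L$, the minimizers are exactly the stripes. Since $U$ has mean zero, this remains true under the constraint $\int_Du=0$. The second theorem needs no compatibility between the period and the domain.

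\begin{theo}\label{T2}
Assume Hypotheses \ref{hyp}, let $q\in I_W$, and let $\Omega\subset\R^2$ be a bounded open set of class $C^2$. Then
\[
\lim_{\eps\to0^+}\eps\inf\cF_\eps=e(q)\,|\Omega| .
\]
If $q>q_c$ and $\eps\cF_\eps[u_\eps]\to e(q)|\Omega|$, then for all $R,\delta>0$ the measure of the set
\begin{equation}\label{bad}
\Big\{x\in\Omega:\ \dist(x,\partial\Omega)>\eps R,\ \ \inf_{w\in\cS}\|u_\eps(x+\eps\,\cdot)-w\|_{L^2(B_R)}>\delta\Big\}
\end{equation}
tends to zero.
\end{theo}

\begin{remark}\label{sine}
The Fourier symbol of the quadratic part of $\cG_q$ has minimum $-(1-\sqrt{1-q})^2$. Consider a sine wave of amplitude $B$ at the optimal frequency.

In case (A) its energy density is at most $\frac12\big(w_0^2-(1-\sqrt{1-q})^2\big)B^2-\frac4\pi w_0^2B+C$. Hence $e(q)<0$ near $\sup I_W$, and $e(q)=-\infty$ for $q\in(0,1)\setminus I_W$. So $I_W$ is the whole range in which the problem has a finite energy density.

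In case (B) the energy density is $\mu(1-B^2+\frac38B^4)-\frac12(1-\sqrt{1-q})^2B^2$. Hence $e(q)<0$ whenever $(1-\sqrt{1-q})^2>(\sqrt6-2)\mu$, and in particular near $\sup I_W$. The physical constants in \cite[Table 1]{FHLZ}, with wells at $\pm1$, give $\mu\approx0.021$. For this value the ground states are stripes at least for $0.19\le q\le0.54$.
\end{remark}

We now fix $q\in I_W$ and write the energy in local form. Set
\[
\lambda:=(1-q)^{-1/2}>1,\qquad\kappa:=\lambda-1,
\]
so that $\kappa/\lambda=1-\sqrt{1-q}$. For a vector field $\sigma$ define
\[
\cL(u,\sigma):=|\nabla u|^2+(\dv\sigma)^2+|\sigma|^2-2\lambda\,\sigma\cdot\nabla u+\lambda^2W(u).
\]
Among fields with zero normal trace, the convex functional $\sigma\mapsto\int_D\cL(u,\sigma)$ has the Euler--Lagrange equation $\sigma=\nabla(\dv\sigma+\lambda u)$. Its solution is $\sigma_u:=\lambda\nabla(1-\Delta)^{-1}u$, and integration by parts gives
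\begin{equation}\label{local}
\lambda^2\cG_q[u;D]=\int_D\cL(u,\sigma_u)\,dx=\min_\sigma\int_D\cL(u,\sigma)\,dx .
\end{equation}
Note that $\sigma_u$ is curl free and belongs to $H^2_{\rm loc}$.

In case (B) we lower the potential far from the wells. The slope of $\sqrt W$ equals $1$ at $s_2:=1/(2\sqrt\mu)$, and
\[
\int_1^{s_2}W\,ds>\Big(\frac1{20}-\frac{2\mu}3\Big)s_2^3\ge\frac{\kappa^2}{3\lambda^2}\,s_2^3 .
\]
Choose $s_1\in(1,s_2)$ with $\lambda^2\int_1^{s_1}W>\kappa^2s_1^3/3$. Redefine $W$ for $|s|>s_1$ by multiplying $(\sqrt W)''$ by a continuous function with values in $[0,1]$ that equals $1$ at $s_1$ and $0$ beyond $s_2$. In Sections 3--5, and in Proposition \ref{rigid}, $W$ denotes this smaller potential. The profile $U$ will satisfy $|U|<s_1$, so the conclusions carry over to the quartic.

In both cases (A) and (B), the function $\sqrt W$ is now convex on $[1,\infty)$, its slope lies in $(0,1]$, and it is eventually affine with slope greater than $\kappa/\lambda$. In case (B) the last property follows from the choice of $s_1$. Therefore
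\begin{equation}\label{f0}
f_0(s):=\lambda^2W(s)\chi_{\{s>1\}}-\kappa^2s^2
\end{equation}
changes sign exactly once on $(0,\infty)$, from negative to positive, and there is a unique $M>0$ with $\int_0^Mf_0=0$. In case (B) we have $M<s_1$.

\section{A Field of Extremals}\label{S3}

Fix a number $e<0$, a candidate for the energy density. For $u\ge0$ in the domain of $W$ set
\[
\rho(u):=\lambda\sqrt{W(u)-e},\qquad k:=\frac{d\rho}{du},\qquad r:=\sqrt{\rho^2+p^2},
\]
where $p$ is a second variable. Then
\begin{equation}\label{k}
k\le0\ \text{ on }[0,1],\qquad 0<k<\lambda\ \text{ and }\ k_u>0\ \text{ on }(1,\infty)\text{ in cases (A), (B)}.
\end{equation}
In cases (A) and (B), let $\hat u>1$ be the point where $k=\kappa$. In case (C), let $\hat u:=1$.

With primes denoting derivatives in $t$ (except in $W'$), we consider the system
\begin{equation}\label{ode}
u'=-v,\quad p'=z,\quad v'=\lambda z-\rho k,\quad z'=p-\lambda v,\quad N'=p^2-v^2,\quad g'=N,
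\end{equation}
and we put $\varphi:=pz-N$. The first four equations are the Euler--Lagrange equations of $\cL$ when $u$ and $\sigma=(p,0)$ depend only on $t=-x_1$. The initial data depend on a parameter $s>\hat s$:
\begin{align*}
\text{(A), (B):}\quad&(u,p,v,z,N,g)=(s,0,0,\rho(s),0,0),&&\hat s:=\hat u,\\
\text{(C):}\quad&(u,p,v,z,N,g)=(1,s,0,z_0(s),N_0(s),g_0(s)),&&\hat s:=0,
\end{align*}
where
\[
z_0(s):=\sqrt{\rho(1)^2+s^2},\qquad N_0(s):=\int_0^s\frac{\tau^2}{z_0(\tau)}\,d\tau,\qquad g_0(s):=\int_0^s\frac{N_0}{z_0}\,d\tau .
\]
In case (C) these data are reached from $(1,0,0,\rho(1),0,0)$ by an \emph{initial segment} on which $u=1$ and $v=0$, and on which all of \eqref{ode} holds except the equation for $v'$. At its end $\varphi=\int_0^sz_0\ge s^2/2$.

Along every solution, including the initial segment,
\begin{equation}\label{energy}
v^2+z^2=r^2,\qquad\varphi'=r^2-\lambda pv .
\end{equation}
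We write $(v,z)=r(\sin\omega,\cos\omega)$ with $\omega(0)=0$. As long as $u,p,v,z\ge0$, we have for $t\ge0$
\begin{align}
r^2\omega'&=\lambda r^2-k\rho z-pv\ge\big(\lambda-\max\{1,k\}\big)r^2>0,\label{omega}\\
(p-v)'&=\rho\,(k-\kappa)-\kappa\,\frac{p+v}{z+\rho}\,(p-v).\label{pv}
\end{align}
In particular $v$, $N$, and $\varphi$ are positive for small $t>0$.

\begin{definition}
Let $T=T(s)$ be the supremum of all $t$ such that $u>0$, $N>0$, and $\varphi\ge0$ on $(0,t)$. The solution on $(0,T]$ is called an \emph{arc}. The number $e$ is \emph{admissible} if every arc ends with $u(T)=0$ or $N(T)=0$.
\end{definition}

On $(0,T)$ we have $pz\ge N>0$, so $p,z>0$. By \eqref{omega}, $v>0$ on $(0,T]$ and $T<\infty$. By \eqref{pv}, $p>v$ for $t>0$ as long as $u\ge\hat u$. Afterwards $p-v$ changes sign at most once, from positive to negative. Consequently,
\begin{equation}\label{exit}
N(T)=0\quad\Longrightarrow\quad u<\hat u,\quad v>p,\quad z<\rho,\quad N'<0\quad\text{at }t=T.
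\end{equation}
Equation \eqref{pv} also shows that for the limiting parameter $s=\hat s$ we have $N<0$ for small $t>0$.

The map $(s,t)\mapsto(u,p)$ has Jacobian $J:=zu_s+vp_s$. Where $J>0$, every quantity is locally a $C^1$ function of $(u,p)$, and we write
\[
a:=-v_u,\quad b:=z_u,\quad c:=z_p,\quad\nu:=v_p,\quad\beta:=g_u,\quad\gamma:=g_p .
\]
We also set
\[
\eta:=v-p\nu,\quad y:=z-pc,\quad m:=z\nu-vc,\quad E:=1-\nu^2-c^2,\quad\Theta:=pvc-\nu N .
\]
The following identities are derived in the Appendix. First,
\begin{gather}
\varphi_u=\lambda p-v,\quad\varphi_p=z,\quad b=\lambda-\nu,\quad N_u=\eta,\quad N_p=pc,\quad z\gamma-v\beta=N,\label{I1}\\
v\nu+zc=p,\qquad zb-va=\rho k,\qquad v\eta+zy=\rho^2,\label{I2}\\
r^2E=\rho^2-m^2,\qquad r^2\eta=v\rho^2-pzm,\qquad r^2y=z\rho^2+pvm,\label{I3}\\
p^2E=\rho^2-\eta^2-y^2,\qquad\eta^2=(1-\nu^2)\rho^2-Ez^2 .\label{I4}
\end{gather}
By \eqref{I2} there is a number $\iota$ with $\rho b-ky=v\iota$ and $\rho a+k\eta=z\iota$. It satisfies
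\begin{equation}\label{I5}
ay+b\eta=\rho\iota,\qquad vr^2\iota=\rho r^2\omega'-(\rho z+kpv)m,\qquad\rho(a\nu-bc)=m\iota-kpE .
\end{equation}
Finally,
\begin{gather}
J'=(a+c)J,\qquad c'=E,\qquad\nu'=bc-a\nu,\qquad(J\iota)'=Jk_uy,\label{E1}\\
(p^2c-N)'=v^2-p^2\nu^2+pc(2z-pc)=\eta^2+2p^2E+p^2c^2,\label{E2}\\
\Theta'=a(pvc+\nu N)+pv(1-\nu^2+E)-bcN,\label{E3}\\
\Big(\frac Jp\,(c\beta+\nu\gamma)\Big)'=\frac{J\Theta}{p^2},\qquad
\Big(\frac J{r^2}\big(v(p-\gamma)-z\beta\big)\Big)'=\frac J{r^2}\,(\lambda N+2\varphi\omega').\label{E4}
\end{gather}

\begin{proposition}\label{key}
On every arc we have $J>0$, $c>0$, $p^2c\ge N$, $\gamma>0$, and
\begin{equation}\label{disc}
\beta^2+\gamma^2\le p\gamma .
\end{equation}
\end{proposition}

\begin{proof}
We first show that on $(0,T)$
\begin{equation}\label{five}
J>0,\qquad\nu>0,\qquad m<\rho,\qquad p^2c>N,\qquad\Theta>0 .
\end{equation}

\noindent\emph{Step 1. Small times.} For any quantity $f$,
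\begin{equation}\label{inverse}
Jf_u=zf_s-p_sf',\qquad Jf_p=vf_s+u_sf'.
\end{equation}
In cases (A) and (B), at $t=0$ we find $J=y=\rho$, $a=c=\beta=\gamma=\iota=0$, $\nu=\nu_0:=\lambda-k(s)\in(0,1)$, and $m=\rho\nu_0$. Hence
\[
p^2c-N\sim\tfrac23(1-\nu_0^2)\rho^2t^3,\qquad\Theta\sim\tfrac23\nu_0(1-\nu_0^2)\rho^2t^3,\qquad c\beta+\nu\gamma=o(t).
\]
In case (C), put $c_0:=s/z_0<1$ and $\alpha:=v'(0)\ge\lambda z_0$. The variational equations give $v_s\sim\lambda c_0t$, $u_s\sim-\lambda c_0t^2/2$, and $J\sim v\sim\alpha t$. The function $zg_s-p_sN$ and its derivative vanish at $t=0$. So, locally uniformly in $s$,
\begin{equation}\label{wall}
c\to c_0,\qquad\nu\sim\lambda c_0t/2,\qquad m\to0,\qquad\beta\to0,\qquad\gamma\to N_0/z_0 .
\end{equation}
Moreover $N_0\le c_0s^2/2$, and $\Theta\sim c_0(\alpha s-\lambda N_0/2)\,t$. In all cases, therefore, \eqref{five} holds for small $t>0$, and the two quantities differentiated in \eqref{E4} tend to $0$ as $t\to0$.

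\medskip\noindent\emph{Step 2. Propagation.} Let $t_1\le T$ be maximal such that \eqref{five} holds on $(0,t_1)$. On this interval $c>0$, $c'\le1$, and $0<\nu\le p/v$. By \eqref{I2}, $a$ is bounded near $t_1$. Hence $J(t_1)>0$, and the other inequalities in \eqref{five} hold weakly at $t_1$.

We claim that $\iota>0$ at all times in $(0,t_1]$ at which $u>1$. By \eqref{E1} this is true for small $t$. At a first zero of $\iota$, \eqref{I5} and \eqref{omega} give $m>0$. Then $y>0$ by \eqref{I3}, so $(J\iota)'>0$, which is impossible.

Suppose that $t_1<T$. Then $N$, $z$, and $c$ are positive at $t_1$. We exclude each possible equality in turn, with all quantities evaluated at $t_1$.

If $\nu=0$, then $\nu'=\lambda c>0$, a contradiction. So $\nu>0$.

Suppose that $m=\rho$. Then $E=0$, and $E>0$ just before $t_1$. Also $\iota>0$. For $u>1$ this is the claim above, while for $u\le1$ it follows from $k\le0$ and
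\[
vr^2\iota=\rho\big(\lambda r^2-(1+k)(\rho z+pv)\big).
\]
By \eqref{E1} and \eqref{I5}, $E'=2\nu(a\nu-bc)=2\nu\iota>0$, a contradiction. So $m<\rho$, and \eqref{I3} yields
\begin{equation}\label{etaE}
\eta\le0\quad\Longrightarrow\quad m>0\ \text{ and }\ E>0 .
\end{equation}

Suppose that $p^2c=N$. Since $\varphi\ge0$, we have $pc\le z$. If $\eta\ge0$, the first expression in \eqref{E2} is positive. If $\eta<0$, the second is positive by \eqref{etaE}. Either way we have a contradiction.

Suppose finally that $\Theta=0$. By \eqref{E3},
\[
\frac cN\,\Theta'=2a\nu c+\nu(1-\nu^2+E)-bc^2 ,
\]
and it suffices to show that this is positive. From $pvc=\nu N\le\nu p^2c$ we get $\eta\le0$. By \eqref{etaE}, $m>0$, $E>0$, and $\nu<1$. It follows that $b>0$, $v<p$, and $z>\rho$. By \eqref{I3} and \eqref{I4}, $0<y\le\rho$.

If $u\le1$, then $va\ge zb$. Thus $a\nu\ge bz\nu/v>bc$, and we are done. If $u>1$, then $\iota>0$ and $k<\lambda=b+\nu$ give
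\[
b|\eta|\le ay,\qquad b(z-\rho)<va+\rho\nu .
\]
In particular $a\ge0$. Put $\vartheta:=(1-\nu^2)/z+E/\rho$. The second identity in \eqref{I4} and $\rho<z$ imply
\[
c^2=\vartheta(z-\rho)+\frac{\eta^2}{z\rho},\qquad\vartheta\rho\le1-\nu^2+E,\qquad\vartheta\le\frac{2(1-\nu^2)}z .
\]
Since $z\nu c=(1-\nu^2)v+|\eta|$, we conclude that
\[
bc^2<\vartheta(va+\rho\nu)+\frac{a|\eta|}z\le\nu(1-\nu^2+E)+2a\nu c .
\]
This is the required inequality. Hence $t_1=T$.

\medskip\noindent\emph{Step 3. Proof of \eqref{disc}.} By \eqref{E4} and Step 1,
\begin{equation}\label{two}
c\beta+\nu\gamma>0,\qquad z\beta\le v(p-\gamma)\qquad\text{on }(0,T].
\end{equation}
Let $t<T$. If $\beta\ge0$, we multiply the second inequality by $v\beta\le z\gamma$, which follows from \eqref{I1}, and obtain \eqref{disc}.

If $\beta<0$, then $\gamma>0$, $\tau:=-\beta/\gamma$ lies in $(0,\nu/c)$, and $N=\gamma(z+v\tau)$. Thus \eqref{disc} reads
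\[
N(1+\tau^2)\le p(z+v\tau).
\]
By convexity it is enough to check this at $\tau=0$ and at $\tau=\nu/c$. At $\tau=0$ it is the inequality $N\le pz$. At $\tau=\nu/c$ it is $N(c^2+\nu^2)\le p^2c$. When $m\ge0$, the latter follows from $E\ge0$ and $N\le p^2c$. When $m<0$, it follows from $z(c^2+\nu^2)\le c(zc+v\nu)=pc$ and $N\le pz$.

By continuity \eqref{disc} also holds at $T$. Together with \eqref{two} it gives $\gamma>0$. If $c(T)=0$, then $N(T)=0$, so $\nu=p/v<1$ by \eqref{exit}, and $c'(T)>0$. This is impossible.
\end{proof}

\section{Proof of the Lower Bound}

Throughout this section $e$ is admissible. Let $\Sigma$ be the set of points $(u,p)$ with $u\ge0$, $W(u)<\infty$, and $p>0$. Let $\cA\subset\Sigma$ be the set covered by the arcs, together with the half-line $u=1$ in case (C). We note that
\begin{equation}\label{phip}
\Big(\frac\varphi p\Big)_p=\frac N{p^2},\qquad\Big(\frac\varphi p-\lambda u\Big)'=\frac{r^2-z\varphi/p}p\ge0\quad\text{along arcs}.
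\end{equation}

\begin{proposition}\label{cover}
Distinct arcs are disjoint, and $\cA=\{(u,p)\in\Sigma:\ p\ge p_*(u)\}$ for a continuous function $p_*$. This function is positive and $C^1$ on $[0,\hat u)$, and it vanishes for $u\ge\hat u$. In $\cA$ we have $N=0$ exactly on the graph of $p_*$.
\end{proposition}

\begin{proof}
Fix a level $u_0$, with $u_0<1$ in case (C). Let $\mathcal O$ be the open set of parameters $s$ whose arc reaches $u=u_0$ with $N>0$. At the point of crossing, $dp/ds=J/v>0$ and $dN/ds=pcJ/v>0$.

If $u_0\ge\hat u$, then $\mathcal O=(u_0,\infty)$, and $p\to0$ as $s\to u_0$. Since $p>v$ and $z>\rho$, we have $p^2\ge2\int_{u_0}^s\rho$, which tends to infinity with $s$. So the level is covered exactly once.

Let $u_0<\hat u$. At each level in $[u_0,\hat u)$ the value of $N$ increases with $s$. Hence $\mathcal O$ is empty or a half-line $(s_*,\infty)$. On the line $u=\hat u$ we have $\varphi/p\to\infty$ as $p\to\infty$. In case (C) this is clear. In the other cases it follows from \eqref{phip}, because $N/p$ is positive and, as $p^2c\ge N$, nondecreasing. On the other hand, where an arc ends with $N=0$ we have $\varphi/p=z<\max_{[0,\hat u]}\rho$. By \eqref{phip}, all large $s$ therefore belong to $\mathcal O$, and $p\to\infty$ as $s\to\infty$.

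We have $s_*>\hat s$, because $N$ becomes negative at once when $s=\hat s$. By continuity and \eqref{exit}, the arc $s_*$ ends at the level $u_0$ with $N=0$. No other arc does so, since all slightly larger parameters would belong to $\mathcal O$. We let $p_*(u_0)$ be the final value of $p$ on this arc. As $N_p>0$, the function $p_*$ is $C^1$. It tends to $0$ at $\hat u$, because near $\hat u$ its graph lies below each fixed arc.
\end{proof}

Thus $\varphi$ and $g$ are $C^1$ functions on $\cA$. By \eqref{wall}, this holds up to the line $u=1$ in case (C). We next extend them to $\cP:=\Sigma\setminus\cA$. For the extensions we keep the notation $v:=\lambda p-\varphi_u$, $z:=\varphi_p$, and $N:=pz-\varphi$. We put $(\beta,\gamma):=\nabla g$ where $g>0$, and $(\beta,\gamma):=0$ where $g=0$. For $\xi\in\R$ let
\begin{equation}\label{Q}
Q(\xi):=r^2-(v+\beta\xi)^2-(z-\gamma\xi)^2-2N\xi+2p\gamma\xi^2 .
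\end{equation}

\begin{proposition}\label{extend}
There are extensions $\varphi\in C^1(\Sigma)$ and $g\in C(\Sigma)\cap C^1(\{g>0\})$ such that on $\Sigma$
\begin{equation}\label{props}
\varphi\ge0,\quad v^2+z^2\le r^2,\quad0\le g\le\frac{p^2}2,\quad\beta^2+\gamma^2\le p\gamma,\quad\Big(1+\frac\gamma p\Big)\frac{\varphi^2}{p^2}<r^2 .
\end{equation}
For all $\xi$ we have $Q(\xi)\ge p\gamma\xi^2$ on $\cA$, and $Q(\xi)>0$ on $\cP$.
\end{proposition}

\begin{proof}
On $\cA$, \eqref{energy} and \eqref{I1} give $Q(\xi)=(2p\gamma-\beta^2-\gamma^2)\xi^2\ge p\gamma\xi^2$. Moreover $\varphi=v\beta+z(p-\gamma)$, so by \eqref{disc}
\begin{equation}\label{phibound}
\varphi^2/p^2\le r^2(1-\gamma/p).
\end{equation}

For $0\le u<\hat u$, let $S(u)\ge0$ and $\ell(u)>1$ be the values of $z=\varphi/p$ and of $v/p$ at $(u,p_*(u))$. By \eqref{phip} and \eqref{I1}, $S_u=\lambda-\ell$. On $\cP$ we set $\varphi:=pS(u)$. This is a $C^1$ extension, with $v=\ell p$, $z=S$, and $N=0$. Writing $K:=r^2-S^2$, we have
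\[
K-v^2=(\ell^2-1)(p_*^2-p^2)>0\qquad\text{on }\cP .
\]

Let $f:=Sv/K$. From each point of $\cP$, follow the solution of $dp/du=-f$ toward larger $u$. It stays in $\{p>0\}$. On the graph of $p_*$ we have $f=z/v$, so there these curves have the direction of the arcs, and they cross the graph transversally by \eqref{exit}. If the curve meets the graph at some $u<\hat u$, we extend $g$ as a constant along it. Otherwise we set $g:=0$. The function $g$ tends to $0$ along the graph as $u\to\hat u$, so the extension is continuous and tends to $0$ as $p\to0$. It is $C^1$ on $\{g>0\}$, also across the graph, because $g'=N=0$ there.

In $\cP\cap\{g>0\}$ we have $\beta=f\gamma$. Along the curves $d\gamma/du=f_p\gamma$, so $\gamma>0$, and
\[
\frac d{du}\log\frac\gamma p=\frac{2S\ell}K\Big(1-\frac{p^2}K\Big),\qquad
\frac d{du}\log\frac{r^2}K=\frac{2S(\lambda-\ell)}K-\frac{2S^2(\rho k-pf)}{r^2K}.
\]
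Adding these, and using $k<\lambda$ and $v^2+S^2\le r^2$, we find
\[
\frac d{du}\log\frac{\gamma r^2}{pK}=\frac{2S}{Kr^2}\big(\lambda r^2-pv-k\rho S\big)\ge0 .
\]
On the graph, $\gamma r^2/(pK)=(\beta^2+\gamma^2)/(p\gamma)\le1$. Hence $\gamma r^2\le pK$ throughout $\cP$. This is \eqref{phibound}, and it also gives $\beta^2+\gamma^2\le\gamma^2(1+S^2/K)\le p\gamma$. Estimating one half of the last term in \eqref{Q} from below by $\gamma^2r^2\xi^2/K$, we obtain
\[
Q(\xi)\ge(K-v^2)\Big(1+\frac{S\gamma\xi}K\Big)^2+p\gamma\xi^2>0 .
\]

The last inequality in \eqref{props} follows from \eqref{phibound} where $\gamma>0$, and from $K>0$ where $\gamma=0$. The bound on $g$ follows from $\gamma\le p$.
\end{proof}

To pass to negative $u$ we need a function that vanishes at $u=0$. We set
\[
\Phi(u,p):=\min\{\varphi(u,p),\lambda up\},\qquad\cC:=\{(u,p)\in\Sigma:\ \varphi\ge\lambda up\}.
\]
On $\cC$ we replace $(v,z,N)$ in \eqref{Q} by the values $(0,\lambda u,0)$ that belong to the function $\lambda up$. By \eqref{props},
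\begin{equation}\label{cut}
Q(\xi)\ge r^2-\lambda^2u^2+2\lambda u\gamma\xi+p\gamma\xi^2\ge r^2-\lambda^2u^2\Big(1+\frac\gamma p\Big)>0\qquad\text{on }\cC .
\end{equation}
We extend $\Phi,z,N,\beta$ as odd functions of $u$, and $g,v,\gamma$ as even functions. This only changes $Q(\xi)$ into $Q(-\xi)$.

Given a function $u$ and a planar field $\sigma$, write $p=|\sigma|$ and $\sigma=pn$, and define
\[
F:=2\Phi(u,p)\,n-\frac{2g(u,p)}{p^2}\big(\sigma\dv\sigma-(\sigma\cdot\nabla)\sigma\big),\qquad\cD:=\cL(u,\sigma)-\lambda^2e+\dv F ,
\]
with $F:=0$ where $\sigma=0$. Note that $|F|\le C|\sigma|(|u|+|\nabla\sigma|)$.

\begin{proposition}\label{calib}
On an open subset of $\R^2$, let $u\in H^1_{\rm loc}$ with $W(u)<\infty$ a.e., and let $\sigma\in H^2_{\rm loc}$ be curl free. Then $F\in W^{1,1}_{\rm loc}$ and $\cD\ge0$ a.e. Almost everywhere on $\{\cD=0\}$,
\begin{equation}\label{eq}
p>0,\qquad(|u|,p)\in\cA\setminus\cC,\qquad\nabla n=0,\qquad\nabla u=v\,n,\qquad\nabla p=-z\,n .
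\end{equation}
\end{proposition}

\begin{proof}
By \eqref{props} and $|\Phi|\le\lambda|u|p$, the maps $(u,\sigma)\mapsto\Phi n$ and $(u,\sigma)\mapsto g\sigma/p^2$ are locally Lipschitz. The gradient of the first grows at most linearly, and that of the second is bounded. So $F\in W^{1,1}_{\rm loc}$. Almost everywhere on $\{\sigma=0\}$ we have $\nabla F=0$, and thus $\cD\ge\rho^2>0$.

On the open set $\{p>0\}$ write locally $n=(\cos\theta,\sin\theta)$. Let the subscripts $n$ and $\perp$ denote derivatives along $n$ and along $n^\perp=(-\sin\theta,\cos\theta)$, and put $\xi:=\dv n=\theta_\perp$. Then $\dv\sigma=p_n+p\xi$, and $p_\perp=p\theta_n$ because $\sigma$ is curl free. The field
\[
p^{-2}\big(\sigma\dv\sigma-(\sigma\cdot\nabla)\sigma\big)=\xi n-\theta_nn^\perp=(\partial_2\theta,-\partial_1\theta)
\]
is divergence free.

The range of $(u,p)$ is a countable union of sets on each of which $(\Phi,g)$ agrees with a $C^1$ pair having the derivatives specified above. Sobolev functions have equal gradients a.e.\ on the set where they coincide, so the chain rule holds with these derivatives. It gives
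\begin{align*}
\dv F={}&2(\lambda p-v)u_n+2z\dv\sigma-2N\xi\\
&-2\xi\big(\beta u_n+\gamma\dv\sigma-p\gamma\xi\big)+2\theta_n(\beta u_\perp+p\gamma\theta_n).
\end{align*}
Completing the squares, we arrive at
\begin{align*}
\cD={}&(u_n-v-\beta\xi)^2+(\dv\sigma+z-\gamma\xi)^2+(u_\perp+\beta\theta_n)^2\\
&+(2p\gamma-\beta^2)\theta_n^2+Q(\xi).
\end{align*}
By Proposition \ref{extend} and \eqref{cut}, every term is nonnegative, and the last one is positive unless $(|u|,p)\in\cA\setminus\cC$. On that set $\gamma>0$. Hence $\cD=0$ forces $\xi=\theta_n=0$, and \eqref{eq} follows.
\end{proof}

Integrating $\cD\ge0$ with $\sigma=\sigma_u$ and using \eqref{local}, we obtain for every flat two-dimensional torus $D$
\begin{equation}\label{lower}
\cG_q[u;D]\ge e\,|D|\qquad\text{for every admissible }e .
\end{equation}

\section{Proof of the Upper Bound}

We show that the best constant obtainable in \eqref{lower} is attained in one dimension. In case (C), integrals along an arc will include the initial segment, so that they always start at a point with $p=v=\varphi=0$.

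Suppose that $\varphi=0$ at a point of an arc with $u=u_0$, and integrate up to that point. Since $(p(u-u_0))'=z(u-u_0)-pv$, we get from \eqref{energy}
\begin{align}
0&=\int\big(v^2+z^2+p^2-2\lambda pv+\rho^2\big)\,dt\label{action}\\
&=\int\Big((v-p)^2+\big(z-\kappa(u-u_0)\big)^2+\rho^2-\kappa^2(u-u_0)^2\Big)dt\ge\int(\rho^2-\kappa^2u^2)\,dt .\nonumber
\end{align}
If $e$ is very negative, then $\rho>\kappa u$ for all $u$, and so $e$ is admissible. We may therefore define
\[
e_*:=\sup\{e<0:\ e\text{ is admissible}\}.
\]

\begin{proposition}\label{amp}
Let $e<0$. If $\varphi$ vanishes somewhere on the arc with parameter $s$, then $s\le M$ in cases (A) and (B), and $s\le2\lambda$ in case (C).
\end{proposition}

\begin{proof}
In case (C), \eqref{phip} gives $0\ge s/2-\lambda$.

In the other cases, by \eqref{action} there is a largest solution $u_1$ of $\rho(u)=\kappa u$. It satisfies $k(u_1)\ge\kappa$, so $u_1\ge\hat u$. The function $f_0$ of \eqref{f0} lies below $\rho^2-\kappa^2u^2$, and hence it is nonpositive on $[0,u_1]$. Thus $u_1\le M$, and we may assume that $s>u_1$. Then $u_0<u_1$ by \eqref{action}.

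As long as $v\le p$, we have $z\ge\rho$ and $v'>0$. Afterwards $v>p$, and $p$ increases. So if $v_1$ is the value of $v$ at the level $u_1$, then $v\le v_1$ for $u\ge u_1$, and $v\ge v_1$ for $u\le u_1$. By \eqref{action},
\[
0\ge\int_{u_0}^s\frac{\rho^2-\kappa^2u^2}v\,du\ge\frac1{v_1}\int_0^sf_0\,du ,
\]
which means that $s\le M$.
\end{proof}

\begin{proposition}\label{orbit}
If $e_*<0$, then $e_*$ is admissible, and for $e=e_*$ the only zero of $\varphi$ in $\cA$ is the point $(0,p_*(0))$. At this point $z=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Existence of a zero.} If $e$ is not admissible, then some solution reaches $\varphi<0$ while $u$ and $N$ are still positive. This property persists for nearby $e$. Hence $e_*$ is admissible.

Let $e_j\downarrow e_*$ with $e_*<e_j<0$. For each $j$ there is an arc with parameter $s_j$ and $\varphi(T_j)=0$. The parameters $s_j$ are bounded by Proposition \ref{amp}. The times $T_j$ are bounded above by \eqref{omega}. They are bounded away from zero because $\varphi(0)\ge0$ and $\varphi'(0)\ge\lambda^2|e_j|$. In the limit we obtain $s$ and $t_0>0$ such that, for $e=e_*$, we have $u,N\ge0$ on $[0,t_0]$ and $\varphi(t_0)=0$. It follows that $s>\hat s$ and, by \eqref{exit}, that $t_0\le T(s)$. So $\varphi$ has a zero in $\cA$.

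\medskip\noindent\emph{Step 2. Location of the zeros.} Since $\varphi\ge0$, \eqref{phip} shows that every zero has the form $(u_0,p_*(u_0))$, with $z=S(u_0)=0$. Suppose that $u_0>0$. Then $S$ has an interior minimum at $u_0$, so $v=\lambda p$ at the end of the corresponding arc. For a constant $\bar u$, the function
\[
\Psi:=2\varphi-pz-(u-\bar u)(\lambda p-v)
\]
therefore vanishes at both ends. By \eqref{ode},
\[
\Psi'=\lambda^2\Big(W(u)-\tfrac12(u-\bar u)W'(u)-e_*\Big).
\]
If $\bar u=1$, this is also true on the initial segment. In cases (A) and (C) we take $\bar u=1$. Then $\Psi'>0$ by Hypotheses \ref{hyp}, a contradiction.

In case (B) we have $s\le M<s_1$, so $W$ is the quartic along the arc. We take $\bar u=\frac12(s+1/s)$ and find
\[
\Psi'>-\lambda^2\mu\,\Pi(u),\qquad\Pi(u):=(u^2-1)(u-s)(u-1/s).
\]
It suffices to prove that $\int_{u_0}^s\Pi\,du/v\le0$, where $v$ is regarded as a function of $u$. On $[0,s]$ the polynomial $\Pi$ is positive only in $(1/s,1)$. Moreover $\Pi(1/u)=-u^{-4}\Pi(u)$ and $W(1/u)=u^{-4}W(u)$. Since $(v^2-\lambda^2W(u))'=2\lambda vz\ge0$, for $1<u<\min\{s,1/u_0\}$ we have
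\[
v(1/u)^2\ge v(1)^2+\lambda^2W(1/u)\ge u^{-4}\big(v(1)^2+\lambda^2W(u)\big)\ge u^{-4}v(u)^2 .
\]
After the substitution $u\mapsto1/u$, the positive part of the integral is thus at most $\int_1^su^{-4}|\Pi|\,du/v$. This is outweighed by the negative part on $(1,s)$, and we again have a contradiction.
\end{proof}

Suppose that $e_*<0$, and take the arc that ends at $(0,p_*(0))$. Let $L$ be its duration, including the initial segment, and set
\[
U(x):=u(T-x),\qquad P(x):=p(T-x),\qquad0\le x\le L .
\]
Then $U(0)=U_x(L)=0$ and $P_x(0)=P(L)=0$. Extend $U$ oddly about $0$ and evenly about $L$, and extend $P$ evenly about $0$ and oddly about $L$. Both functions are then $C^1$ and $4L$-periodic. By \eqref{action},
\begin{equation}\label{mean}
\frac1{4L}\int_0^{4L}\cL(U,P)\,dx=\lambda^2e_* .
\end{equation}
By \eqref{local} this gives $e(q)\le e_*$. If $e_*=0$, the same inequality follows by testing with $u=1$. Applying \eqref{lower} to functions of one variable, we conclude that
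\begin{equation}\label{ee}
e(q)=e_* .
\end{equation}
In case (B) we have $|U|\le M<s_1$, so \eqref{lower} and \eqref{ee} hold for the unmodified quartic as well.

\section{Rigidity and Proof of the Main Theorems}

\begin{proposition}\label{rigid}
Let $e=e_*<0$, and let $(u,\sigma)$ be as in Proposition \ref{calib} on all of $\R^2$. If $\cD=0$ a.e., then $u\in\cS$.
\end{proposition}

\begin{proof}
By \eqref{eq}, the open set $\{p>0\}$ has full measure. Let $O$ be one of its components. In $O$ the vector $n$ is constant, and $(u,p)$ is locally an absolutely continuous function of $\tau=x\cdot n$ with
\[
\frac{du}{d\tau}=v(u,p),\qquad\frac{dp}{d\tau}=-z(u,p).
\]
Here $v$ and $z$ are the functions of Section \ref{S3}, extended by parity. By continuity, at all points of $O$ we have $(|u|,p)\in\cA$ and $\varphi(|u|,p)\le\lambda|u|p$.

Consider a maximal segment in $O$ with direction $n$. By the symmetry $(u,\tau)\mapsto(-u,-\tau)$, we may start at a point of it with $u>0$. Let $\tau$ decrease. While $u>0$, the value of $p$ does not decrease, so we remain in $O$. In case (C) the solution cannot stay on the line $u=1$, since $p$ would become unbounded while $p^2/2\le\varphi\le\lambda p$. Hence it follows an arc. This arc cannot end with $u>0$, because by \eqref{exit} the solution would then leave $\cA$. So it ends with $u=0$ and $\varphi=0$, that is, at $(0,p_*(0))$.

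The solution through this point is unique in both directions. Indeed, the system is $C^1$ on each side of $u=0$, except on the lines $|u|=1$ in case (C). Once one of these lines is reached, the monotonicity of $u$ keeps the solution on it. Thus, for some $\tau_0$, the segment is $\{|\tau-\tau_0|<L\}$, and on it $(u,p)=(U,P)(\tau-\tau_0)$.

The number $\tau_0$ is locally constant, and hence constant, in $O$. Since $p$ is continuous, $O$ is a full strip of width $2L$. The strips are disjoint and cover almost all of the plane, so they are parallel and adjacent. The traces of $u$ on the two sides of a strip are $\pm U(L)\neq0$. As $u\in H^1_{\rm loc}$, the vector $n$ changes sign from each strip to the next. Therefore $u\in\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Inequality \eqref{main} follows from \eqref{lower} and \eqref{ee}. The function $e(q)$ is nonpositive and nonincreasing, and its zero set is closed. If $q>q_c$, then $e_*<0$, and equality in \eqref{main} forces $\cD=0$. So $u\in\cS$ by Proposition \ref{rigid}. The converse follows from \eqref{mean} and \eqref{local}.

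In cases (A) and (B) we have $q_c<\sup I_W$ by Remark \ref{sine}. In case (C), a smooth approximation of a square wave has negative energy for $q=1$, and hence for $q$ near $1$.

To see that $q_c>0$, note that $W\ge\delta W_0$ for some $\delta>0$. For the potential $\delta W_0$ and a disk $\Omega$, \cite[Proposition 3.3]{FHLZ} gives $q_0>0$ such that $\cF_\eps\ge-C\eps^3$ whenever $0<q\le q_0$ and $\eps$ is small. If $e(q)$ were negative for such a $q$, then cutting off a periodic field $\sigma$ near $\partial\Omega$ in \eqref{local} would give $\inf\cF_\eps\to-\infty$. Hence $q_c\ge q_0$.

Finally, for $q<q_c$ the functional $\cG_q$ is a convex combination of $\cG_{q_c}\ge0$ and $\cG_{-1}$, with weight $(q_c-q)/(1+q_c)$ on the latter. Since $\cG_{-1}[u;D]\ge\int_D(W(u)+|\nabla u|^2)\,dx$, assertion 1 follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $D:=\Omega/\eps$. If $e(q)<0$, we use $u=U(x_1)$ and $\sigma=\min\{1,\dist(x,\partial D)\}\,(P(x_1),0)$ in \eqref{local}. By \eqref{mean},
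\[
\inf\cG_q[\,\cdot\,;D]\le e(q)|D|+C/\eps .
\]
If $e(q)=0$, we use $u=1$. For the remaining assertions we may work with the modified potential in case (B).

\medskip\noindent\emph{Step 1. The lower bound.} Let $\cG_q[u;D]\le|D|$, and put $h:=(1-\Delta)^{-1}u$ and $\sigma:=\lambda\nabla h$. The density
\[
\widetilde\cL:=\cL+2\kappa\dv(u\sigma)=|\nabla u-\sigma|^2+(\dv\sigma+\kappa u)^2+\lambda^2W(u)-\kappa^2u^2
\]
has the same integral as $\cL$, and $\lambda^2W(u)-\kappa^2u^2\ge u^2/C-C$. Together with interior elliptic estimates, this gives
\[
\int_D\big(u^2+|\nabla u|^2+h^2+|\sigma|^2\big)dx+\int_{\{\dist(x,\partial D)>1\}}|\nabla\sigma|^2dx\le C\eps^{-2}.
\]
Let $\zeta:=\min\{1,\sqrt\eps\,(\dist(x,\partial D)-1)_+\}$. The set $\{\zeta<1\}$ has measure at most $C\eps^{-3/2}$, and $\widetilde\cL\ge-C$. Hence, for every admissible $e$,
\begin{align}
0\le\int_D\zeta\cD\,dx&=\int_D\Big(\zeta(\widetilde\cL-\lambda^2e)-\nabla\zeta\cdot(F-2\kappa u\sigma)\Big)dx\nonumber\\
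&\le\lambda^2\big(\cG_q[u;D]-e|D|\big)+C\eps^{-3/2}.\label{defect}
\end{align}
We multiply by $\eps^2$, let $\eps\to0$, and then let $e\to e_*$. This proves the first assertion.

\medskip\noindent\emph{Step 2. The local structure.} Let $q>q_c$ and $e=e_*$, and apply Step 1 to $u=u_\eps(\eps\,\cdot)$. By \eqref{defect}, $\int_D\zeta\cD\le\delta_\eps\eps^{-2}$ for some positive numbers $\delta_\eps\to0$. Suppose that, along a sequence, the measure of \eqref{bad} stays bounded away from zero. By Fubini's Theorem there are points $x_\eps\in D$ such that $\eps x_\eps$ belongs to \eqref{bad}, $\dist(x_\eps,\partial D)>2\eps^{-1/2}$, and
\[
\int_D\exp(-|x-x_\eps|)\big(u^2+|\nabla u|^2+h^2+\delta_\eps^{-1}\zeta\cD\big)dx\le C .
\]
We translate $x_\eps$ to the origin. Along a subsequence, $u$ converges weakly in $H^1_{\rm loc}(\R^2)$, and $h$ converges weakly in $H^3_{\rm loc}(\R^2)$. Then $F$ converges in $L^1_{\rm loc}$. For every test function $\psi\ge0$, the expression
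\[
\int\psi\cD\,dx=\int\big(\psi(\cL-\lambda^2e)-\nabla\psi\cdot F\big)dx
\]
is therefore lower semicontinuous along the subsequence. So the limit satisfies $\cD=0$, and by Proposition \ref{rigid} it belongs to $\cS$. Since $u$ converges strongly in $L^2(B_R)$, this contradicts the definition of \eqref{bad}.
\end{proof}

\section*{Appendix}

We derive \eqref{I1}--\eqref{E4}.

\medskip\noindent\emph{The identities \eqref{I1}--\eqref{I5}.} By \eqref{energy}, $\varphi'=(\lambda p-v)u'+zp'$. The quantity $\varphi_s-(\lambda p-v)u_s-zp_s$ vanishes at $t=0$, and its derivative in $t$ is $vv_s+zz_s-\rho ku_s-pp_s=0$. This gives $\nabla\varphi$. The rest of \eqref{I1} follows from $\varphi_{up}=\varphi_{pu}$, $N=pz-\varphi$, and $g'=N$. Differentiating $v^2+z^2=r^2$ gives \eqref{I2}.

From \eqref{I2} and the definition of $m$,
\[
r^2\nu=pv+zm,\qquad r^2c=pz-vm ,
\]
and \eqref{I3} follows. The first identity in \eqref{I4} is the expansion of $\eta^2+y^2$. The second follows from
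\[
z^2c^2-\eta^2=(p-v\nu)^2-(v-p\nu)^2=(1-\nu^2)(z^2-\rho^2).
\]
The first and third identities in \eqref{I5} are linear combinations of the two equations defining $\iota$, where we use $v\eta+zy=\rho^2$ and $\nu\eta+cy=pE$. For the second, insert the formulas for $r^2\nu$ and $r^2y$ into $v\iota=\rho(\lambda-\nu)-ky$.

\medskip\noindent\emph{The identities \eqref{E1}--\eqref{E3}.} The formula for $J'$ is Liouville's. Since $f'=-vf_u+zf_p$, we have
\[
(f_u)'=(f')_u-af_u-bf_p,\qquad(f_p)'=(f')_p+\nu f_u-cf_p .
\]
By \eqref{inverse}, these formulas require only that $f$ and $f'$ be $C^1$ in $(s,t)$. They give $c'$ and $\nu'$, and also
\[
\beta'=\eta-a\beta-b\gamma,\qquad\gamma'=pc+\nu\beta-c\gamma .
\]
Next, $y'=-vb-pE$ and $b'=a\nu-bc$. Hence, by \eqref{I5},
\[
(v\iota)'=(\rho b-ky)'=\rho(a\nu-bc)+kpE+vk_uy=m\iota+vk_uy .
\]
As $v'=va+z\nu$, this yields $\iota'=-(a+c)\iota+k_uy$, which completes \eqref{E1}. Formulas \eqref{E2} and \eqref{E3} follow from the product rule, $v'=va+z\nu$, and $zc=p-v\nu$.

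\medskip\noindent\emph{The identities \eqref{E4}.} For $Y:=c\beta+\nu\gamma$ the formulas above give
\[
Y'=-(a+c)Y+cv+\beta,\qquad p\beta=zY-\nu N ,
\]
which prove the first identity.

For the second, let $G:=p^2/2-g$ and $\chi:=(vu_s-zp_s)/r^2$. Then $G'=\varphi$, $u_s=zJ/r^2+v\chi$, and $p_s=vJ/r^2-z\chi$. By \eqref{inverse},
\[
\frac J{r^2}\big(v(p-\gamma)-z\beta\big)=G_s+\varphi\chi .
\]
We compute $\varphi_s+\varphi'\chi=\lambda p(u_s-v\chi)=\lambda pzJ/r^2$ and
\[
(r^2\chi)'=\lambda J-2(\rho ku_s+pp_s)=J(2\omega'-\lambda)+(r^2)'\chi .
\]
Hence $(G_s+\varphi\chi)'=Jr^{-2}\big(\lambda pz+\varphi(2\omega'-\lambda)\big)=Jr^{-2}(\lambda N+2\varphi\omega')$.

\begin{thebibliography}{99}

\bibitem{BKM} D. Brazke, H. Kn\"upfer, and A. Marciniak-Czochra. $\Gamma$-limit for a sharp interface model related to pattern formation on biomembranes. arXiv:2207.01974, 2022.

\bibitem{DKR} S. Daneri, A. Kerschbaum, and E. Runa. One-dimensionality of the minimizers for a diffuse interface generalized antiferromagnetic model in general dimension. arXiv:1907.06419, 2019.

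\bibitem{DR} S. Daneri and E. Runa. A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions. arXiv:2406.13773, 2024.

\bibitem{DMSS} G. Di Fratta, C. B. Muratov, T. M. Simon, and V. V. Slastikov. Uniqueness and radial symmetry of magnetic skyrmions. arXiv:2611.02141, 2026.

\bibitem{FHLZ} I. Fonseca, G. Hayrapetyan, G. Leoni, and B. Zwicknagl. Domain formation in membranes near the onset of instability. arXiv:1606.06583, 2016.

\bibitem{GHPZ} J. Ginster, G. Hayrapetyan, A. Pe\v si\'c, and B. Zwicknagl. A sharp interface limit of a nonlocal variational model for pattern formation in biomembranes. \emph{SIAM J. Math. Anal.}, 56, 2024.

\bibitem{GPZ} J. Ginster, A. Pe\v si\'c, and B. Zwicknagl. Nonlinear interpolation inequalities with fractional Sobolev norms and pattern formation in biomembranes. arXiv:2409.16134, 2024.

\bibitem{GLL} A. Giuliani, J. L. Lebowitz, and E. H. Lieb. Periodic minimizers in 1D local mean field theory. arXiv:0712.2330, 2007.

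\bibitem{KSA} S. Komura, N. Shimokawa, and D. Andelman. Tension-induced morphological transition in mixed lipid bilayers. \emph{Langmuir}, 22:6771--6774, 2006.

\bibitem{LA} S. Leibler and D. Andelman. Ordered and curved meso-structures in membranes and amphiphilic films. \emph{J. Phys. (France)}, 48:2013--2018, 1987.

\bibitem{Mu} S. M\"uller. Singular perturbations as a selection criterion for periodic minimizing sequences. \emph{Calc. Var. Partial Differential Equations}, 1:169--204, 1993.

\bibitem{R1} D. Reggiani. Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies. arXiv:2610.08485, 2026.

\bibitem{R2} D. Reggiani. A calibration approach to lamellar minimizers of the Ohta--Kawasaki and Yukawa energies. arXiv:2612.39434, 2026.

\bibitem{RW} X. Ren and J. Wei. The soliton-stripe pattern in the Seul--Andelman membrane. \emph{Physica D}, 188:277--291, 2004.

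\bibitem{RKG} S. Rozovsky, Y. Kaizuka, and J. T. Groves. Formation and spatio-temporal evolution of periodic structures in lipid bilayers. \emph{J. Am. Chem. Soc.}, 127:36--37, 2005.

\bibitem{SA} M. Seul and D. Andelman. Domain shapes and patterns: the phenomenology of modulated phases. \emph{Science}, 267:476--483, 1995.

\end{thebibliography}

\end{document}
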